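\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bt}{\boxtimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

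\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Unitary $C_2$-cofinite vertex operator algebras]
{Rationality of unitary $C_2$-cofinite vertex operator algebras and
generalized parafermion algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every unitary $C_2$-cofinite vertex operator algebra is
rational, and that a unitary vertex operator algebra is $C_2$-cofinite as
soon as it is generated by $C_2$-cofinite unitary subalgebras. As an
application, we attach to any two Dynkin diagrams of type $ADE$ a pair of
unitary, rational and $C_2$-cofinite vertex operator algebras, which are
commutants of each other in a lattice vertex operator algebra. We determine
their central charges and show that their characters are given by Nahm
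sums. The parafermion algebra of $sl_2$ with level $k$ is the case
$(A_1,A_{k-1})$.
\end{abstract}

\maketitle

\section{Introduction}
Rationality and $C_2$-cofiniteness are the two finiteness conditions on
which the representation theory of vertex operator algebras rests. Both are
hard to verify for an algebra which is given as a subalgebra of a known one.
A basic example is the parafermion algebra $K_0$ of $sl_2$ with level $k$,
which sits in the lattice vertex operator algebra $V_{\sqrt{2}A_{k-1}}$
\cite{LY}. Dong, Lam and Yamada \cite{DLY} established the two conditions
for $k \le 6$ by computing singular vectors, and conjectured them for all
$k$. Their conjecture was settled in \cite{ALY, DR}. Part of their
motivation came from the moonshine vertex operator algebra $V^\natural$
\cite{FLM}, where one meets subalgebras generated by several noncommuting
copies of such small algebras.

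Two general questions arise. The first is when $C_2$-cofiniteness implies
rationality. It does not always do so, as the symplectic fermions and the
triplet algebras show \cite{Abe, AM}, but these algebras are not unitary.
McRae \cite{McRae} proved the implication for simple self-dual algebras of
CFT type whose Zhu algebra is semisimple. The second question is whether an
algebra generated by rational and $C_2$-cofinite subalgebras inherits these
properties. Here the strongest result we know is the criterion of Dong, Jiao
and Xu \cite[Theorem 3.1]{DJX}, which extends an argument of T.-C. Huang for
the Haagerup vertex operator algebra. It applies to a unitary vertex
operator algebra whose conformal vector is a linear combination, with
positive coefficients, of the conformal vectors of regular subalgebras,
provided that the nonvacuum irreducible modules of those subalgebras have
positive weights.

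In this paper, we answer both questions for all unitary vertex operator
algebras. \emph{Every unitary $C_2$-cofinite vertex operator algebra is
rational} (Theorem \ref{thm:rational}). \emph{Every unitary vertex operator
algebra generated by $C_2$-cofinite unitary subalgebras is $C_2$-cofinite,
and hence rational} (Theorem \ref{thm:C2}). No relation among the conformal
vectors and no information about modules is required. For instance, any set
of Ising vectors in the real form of $V^\natural$ generates a rational and
$C_2$-cofinite subalgebra (Corollary \ref{cor:join}). The converse
implication, from rationality to $C_2$-cofiniteness, is not treated here.

We then use these theorems to construct a family of rational vertex operator
algebras containing $K_0$. Let $X$ and $Y$ be Dynkin diagrams of type $ADE$,
with ranks $r_X$, $r_Y$, Coxeter numbers $h_X$, $h_Y$ and Cartan matrices
$C_X$, $C_Y$. It has long been expected that the Nahm sum with matrix $C_X
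\otimes C_Y^{-1}$ is a character of a rational conformal field theory of
central charge $r_Xr_Yh_X/(h_X+h_Y)$ (see \cite{KKMM, Nahm, SW}). If one of
the diagrams is of type $A$, the candidate is a commutant of an affine or
Heisenberg subalgebra, and a level-rank duality is known when both are of
type $A$ \cite{JL}. For $Y = E_8$, algebras generated by Ising vectors with
this central charge were constructed by Chen and Lam \cite{CL}. We construct
the expected theory $K(X,Y)$ for every pair and prove that it is unitary,
rational and $C_2$-cofinite. Moreover, $K(X,Y)$ and $K(Y,X)$ are commutants
of each other in the vertex operator algebra of the tensor product of the
two root lattices (Theorems \ref{thm:K} and \ref{thm:XY}).

The paper is arranged in five further sections. In Section \ref{Sect:C2}, we
show that the vectors whose adjoint component operators are bounded on the
orthogonal complements of the spaces $C_N(V)$ form a subalgebra. The idea of
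bounding $L(0)$ on the orthogonal complement of $C_2(V)$ appears in
\cite{DJX}. Working with all $N$ and all component operators at once is what
removes the need for a linear relation.

In Section \ref{Sect:rational}, we express the norm of a matrix coefficient
of an arbitrary module as a product of two intertwining operators.
Positivity of the norm excludes negative weights and Jordan blocks in weight
$0$. We combine the resulting estimates with a variant of the braid argument
of Etingof and Penneys \cite{EP} to show that the vacuum module is
projective. Rigidity of the module category is not assumed.

Section \ref{Sect:leading} concerns leading terms in a lattice vertex
operator algebra. In Section \ref{Sect:WY}, we determine the leading terms
for the building block $W_Y = K(A_1,Y)$. The algebras $K(X,Y)$ are
constructed in Section \ref{Sect:K}, in the more general setting of two
commuting Cartan matrices.

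We follow the conventions of \cite{FLM, LL} and write $Y(a,z) = \sum_{n \in
\Z} a_n z^{-n-1}$ and $L(n) = \om_{n+1}$. The character $\ch M$ is the trace
of $q^{L(0)}$ on $M$. For a tuple $m = (m_i)$ of nonnegative integers, we
set $(q)_m = \prod_i \prod_{n=1}^{m_i}(1-q^n)$.

\section{The orthogonal complement of $C_N(V)$}\label{Sect:C2}
By a unitary vertex operator algebra we mean a vertex operator algebra $V =
\oplus_{n \ge 0} V_n$ with $V_0 = \C\1$, together with an antilinear
involutive automorphism $\theta$ and an invariant bilinear form $\la
\,\cdot\,,\,\cdot\, \ra$ such that $(u|v) = \la \theta u, v \ra$ is a
positive definite Hermitian form with $(\1|\1) = 1$ \cite{DLin, CKLW}. Such
a $V$ is simple and self-dual. The adjoint of a component operator of a
homogeneous vector $a$ is
\begin{equation}\label{eq:adjoint}
a_n^\ast = (-1)^{\wt a} \sum_{j \ge 0} \frac{1}{j!}
\big(L(1)^j \theta a\big)_{2\wt a - n - j - 2}.
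\end{equation}

A vertex subalgebra $U$ is said to be unitary if it is invariant under
$\theta$ and $L(1)$. In this case $U$ is a unitary vertex operator algebra
with a conformal vector $\om_U$, and $(\om_U)_{n+1} = L(n)$ on $U$ for $n =
0, \pm 1$. Its commutant $U^c = \ker (\om_U)_0$ is a unitary subalgebra with
conformal vector $\om - \om_U$ \cite[Section 5]{CKLW}. The vertex subalgebra
generated by any family of unitary subalgebras is unitary.

For $N \ge 2$, let
\begin{equation*}
C_N(V) = \spn\{ a_{-n}v \,|\, a, v \in V,\ n \ge N\},
\end{equation*}
and let $S_N$ be its orthogonal complement in $V$. Thus $S_N$ is a graded
subspace, and it consists of the vectors annihilated by $a_{-n}^\ast$ for
all $a \in V$ and $n \ge N$. If $n \ge N + |k|$, then
\begin{equation*}
b_k a_{-n} v = a_{-n} b_k v + \sum_{j \ge 0} \binom{k}{j} (b_j a)_{k-n-j} v
\end{equation*}
lies in $C_N(V)$. Hence
\begin{equation}\label{eq:shift}
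b_k^\ast S_N \subset S_{N+|k|} \quad \text{for } b \in V,\ k \in \Z.
\end{equation}

Let $\CB$ be the set of all $b \in V$ such that for every $k \in \Z$ and $N
\ge 2$, the restriction of $b_k^\ast$ to $S_N$ is bounded with respect to
the norm $\|v\| = (v|v)^{1/2}$.

\begin{lem}\label{lem:B}
$(1)$ $\CB$ is a vertex subalgebra of $V$.

$(2)$ $\CB$ contains every $C_2$-cofinite unitary subalgebra of $V$.
\end{lem}

\begin{proof}
Clearly, $\CB$ is a subspace containing $\1$. Let $a, b \in \CB$ and
$\varphi \in S_N$. Taking the adjoint of the iterate formula, we have
\begin{equation*}
(a_m b)_k^\ast \varphi = \sum_{j \ge 0} (-1)^j \binom{m}{j} \big(
b_{k+j}^\ast a_{m-j}^\ast \varphi - (-1)^m a_j^\ast b_{m+k-j}^\ast \varphi
\big).
\end{equation*}
The terms with $j \ge N + |m| + |k|$ vanish for all $\varphi \in S_N$. Each
of the remaining terms is a bounded operator on $S_N$ by \eqref{eq:shift}.
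This proves (1).

Let $U$ be a $C_2$-cofinite unitary subalgebra. The operator $L(0) -
(\om_U)_1$ is self-adjoint, preserves each $V_n$ and commutes with the
action of $U$. Its eigenspaces are ordinary $U$-modules with a positive
definite invariant form. Hence $V = \oplus_s M^s$ is an orthogonal direct
sum of irreducible $U$-modules. There are only finitely many isomorphism
classes of irreducible $U$-modules. By Schur's lemma, an isomorphism between
two summands can be rescaled to an isometry.

Fix $b \in U$, $k$ and $N$. Let $F^s$ be the orthogonal complement in $M^s$
of the span of the vectors $a_{-n}v$ with $a \in U$, $v \in M^s$, $n \ge N$.
An irreducible module for a $C_2$-cofinite vertex operator algebra of CFT
type is $C_N$-cofinite \cite{Buhl}, so $F^s$ is finite dimensional. By
\eqref{eq:adjoint}, $b_k^\ast$ preserves $M^s$, and its norm on $F^s$
depends only on the isomorphism class of $M^s$. Thus $b_k^\ast$ is bounded
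on $\oplus_s F^s$. This space contains $S_N$, and (2) follows.
\end{proof}

\begin{thm}\label{thm:C2}
Let $V$ be a unitary vertex operator algebra. If $\om$ lies in the vertex
subalgebra generated by a family of $C_2$-cofinite unitary subalgebras, then
$V$ is $C_2$-cofinite.
\end{thm}

\begin{proof}
By Lemma \ref{lem:B}, $\om \in \CB$. Thus $L(0) = \om_1^\ast$ is bounded on
the graded space $S_2$. For large $n$ we have $S_2 \cap V_n = 0$, that is,
$V_n \subset C_2(V)$.
\end{proof}

\section{Modules for a unitary $C_2$-cofinite algebra}\label{Sect:rational}
In this section $V$ is unitary and $C_2$-cofinite. Let $\CC$ be the category
of grading-restricted generalized $V$-modules. For $M \in \CC$, we denote by
$M_{[\lambda]}$ the generalized eigenspace for $L(0)$ with eigenvalue
$\lambda$, and by $M'$ the contragredient module. The elements of
$M_{[\lambda]}$ are said to be homogeneous of weight $\lambda$. No Hermitian
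form on $M$ is assumed. Intertwining operators may involve logarithms, and
they are evaluated at positive real numbers by means of the real logarithm.
We use the following known facts.

\medskip\noindent
(i) Zhu's algebra $A(V)$ is finite dimensional, and there are finitely many
irreducible modules. Every finitely generated weak module belongs to $\CC$.
Every object of $\CC$ has finite length, and its weights are rational
numbers \cite{ABD, Huang, Miyamoto}.

\medskip\noindent
(ii) $\CC$ is a braided monoidal category with unit $V$, and its tensor
product $\bt$ is right exact \cite{Huang, HLZ} (see \cite[Section 2]{McRae}
also). There is an intertwining operator $\CY_\bt$ of type $\binom{M_1 \bt
M_2}{M_1\ M_2}$ whose coefficients span $M_1 \bt M_2$. Composition with
$\CY_\bt$ identifies $\Hom(M_1 \bt M_2, M_3)$ with the space of intertwining
operators of type $\binom{M_3}{M_1\ M_2}$. The unit isomorphism $M \bt V \to
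M$ corresponds to
\begin{equation*}
\CY_M(w,z)v = e^{zL(-1)}Y_M(v,-z)w.
\end{equation*}

\medskip\noindent
(iii) Let $\CY_1$ and $\CY_2$ correspond to $f_1 : M_1 \bt M \to M_4$ and
$f_2 : M_2 \bt M_3 \to M$. Let $\CY_3$ correspond to $f_1 \circ (\id \bt
f_2)$, regarded as a morphism on $(M_1 \bt M_2) \bt M_3$ by associativity.
Then
\begin{equation*}
\la u, \CY_1(w_1,1+s)\CY_2(w_2,1)w_3 \ra = \la u,
\CY_3(\CY_\bt(w_1,s)w_2,1)w_3 \ra
\end{equation*}
for $0 < s < 1$, $u \in M_4'$ and $w_i \in M_i$. Both sides converge
absolutely as sums over the weights of the intermediate module \cite{Huang,
HLZ}.

\medskip
Let $t_\lambda = t_\lambda(w_1,w_2)$ be the component of weight $\lambda$ of
$\CY_\bt(w_1,1)w_2$. By (iii) and the $L(0)$-conjugation formula,
\begin{equation}\label{eq:expansion}
\begin{split}
& \la u, \CY_1(s^{L(0)}w_1,1+s)\CY_2(s^{L(0)}w_2,1)w_3 \ra\\
& \qquad = \sum_{\lambda} \sum_{j \ge 0} \frac{s^\lambda (\log s)^j}{j!} \la
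u, \CY_3((L(0)-\lambda)^j t_\lambda,1)w_3 \ra.
\end{split}
\end{equation}
Here $\lambda$ runs over finitely many sets of the form $h + \Z_{\ge 0}$.
The nilpotent part $D$ of $L(0)$ is a nilpotent endomorphism of the module
$M_1 \bt M_2$, so $j$ is bounded. Applying the convergence of iterates to
the intertwining operators $D^j s^{-D}\CY_\bt$, we see that the double
series converges absolutely. Thus its behavior as $s \to 0$ is governed by
its lowest terms.

We now bring in the unitary structure. For $w \in M$ and $u \in M'$, define
a linear functional on $V$ by $\ell_{u,w}(v) = \la u, \CY_M(w,1)v \ra$. If
$u$ and $w$ are homogeneous, then
\begin{equation}\label{eq:homogeneity}
\la u, \CY_M(w,z)v \ra = z^{\wt u - \wt w - n}\ell_{u,w}(v) \quad \text{for
} v \in V_n.
\end{equation}
Choose an orthonormal basis $E$ of $V$ consisting of homogeneous vectors
fixed by $\theta$. It is orthonormal for the bilinear form also. Set
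\begin{equation*}
\|\ell\|_s^2 = \sum_{v \in E} (1+s)^{-\wt v}|\ell(v)|^2.
\end{equation*}

Let $\CE_M$ be the intertwining operator of type $\binom{V}{M\ M'}$ which is
adjoint to $\CY_M$ \cite{HLZ}. That is,
\begin{equation*}
\la \CE_M(w,z)u, v \ra = \la u,
\CY_M(e^{zL(1)}e^{\pi\sqrt{-1}L(0)}z^{-2L(0)}w, z^{-1})v \ra.
\end{equation*}
With $\Xi = e^{L(1)}e^{\pi\sqrt{-1}L(0)}$, we have
\begin{equation}\label{eq:E}
\CE_M(w,1)u = \sum_{v \in E} \ell_{u,\Xi w}(v)\, v.
\end{equation}

The complex conjugate space $\overline{M}$ is an object of $\CC$ under the
action $a_n \bar{w} = \overline{(\theta a)_n w}$, and
$\ell_{\bar{u},\bar{w}}(v) = \overline{\ell_{u,w}(v)}$ for $v \in E$. Hence
\eqref{eq:homogeneity} and \eqref{eq:E} give, for homogeneous $u$ and $w$,
\begin{equation}\label{eq:norm}
(1+s)^{\wt u - \wt w}\|\ell_{u,w}\|_s^2 = \la u,
\CY_M(w,1+s)\CE_{\overline{M}}(\Xi^{-1}\bar{w},1)\bar{u} \ra.
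\end{equation}

\begin{prop}\label{prop:weights}
For every $M \in \CC$, all weights of $M$ are nonnegative and $L(0)M_{[0]} =
0$.
\end{prop}

\begin{proof}
The lowest weight space of any object of $\CC$ is an $A(V)$-module on which
$[\om]$ acts as $L(0)$. Since $A(V)$ is finite dimensional, there is a
smallest number $h$ among the weights of all objects of $\CC$. For the same
reason, there is a largest integer $p \ge 0$ such that $(L(0)-h)^p M_{[h]}
\ne 0$ for some $M \in \CC$. Note that $h \le 0$.

Take such an $M$, and $w \in M_{[h]}$, $u \in M'_{[h]}$ with $\la u,
(L(0)-h)^p w \ra \ne 0$. Since $L(1)$ annihilates $\overline{M}_{[h]}$, the
operator $\Xi^{-1}$ commutes with $s^{L(0)}$ on this space. Replace $w$ with
$s^{L(0)}w$ in \eqref{eq:norm} and apply \eqref{eq:expansion}. The module $M
\bt \overline{M}$ belongs to $\CC$, so the choice of $h$ and $p$ implies
that
\begin{equation*}
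\|\ell_{u,s^{L(0)}w}\|_s^2 = O(s^h |\log s|^p) \quad \text{as } s \to 0.
\end{equation*}
On the other hand, the term of weight $0$ in the sum defining the norm is
\begin{equation*}
|\la u, s^{L(0)}w \ra|^2 \ge \kappa\, s^{2h}|\log s|^{2p}
\end{equation*}
for some $\kappa > 0$ and all small $s$. All other terms are nonnegative.
Thus $s^h|\log s|^p$ is bounded as $s \to 0$, and so $h = p = 0$.
\end{proof}

Suppose that $L(0)w_i = h_i w_i$ for $i = 1,2$. By Proposition
\ref{prop:weights}, \eqref{eq:expansion} becomes
\begin{equation}\label{eq:limit}
\lim_{s \to 0} s^{h_1+h_2} \la u, \CY_1(w_1,1+s)\CY_2(w_2,1)w_3 \ra = \la u,
\CY_3(t_0(w_1,w_2),1)w_3 \ra.
\end{equation}
If $L(0)w = hw$, then $\Xi^{-1}\bar{w}$ is a sum of eigenvectors for $L(0)$
with eigenvalues at most $h$. Hence \eqref{eq:norm} and \eqref{eq:limit}
imply that
\begin{equation}\label{eq:bound}
\|\ell_{u,w}\|_s = O(s^{-h}) \quad \text{if } L(0)w = hw.
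\end{equation}

Next, we show that the right hand side of \eqref{eq:limit} cannot always
vanish. Let $W$ be an irreducible module and let $\ev : W' \bt W \to V$ be
the morphism corresponding to $\CE_{W'}$. It is nonzero, and so it is
surjective. We suppress the unit and associativity isomorphisms and set
\begin{equation*}
Z = \id_W \bt \ev : (W \bt W') \bt W \longrightarrow W.
\end{equation*}
Let $\CY_Z$ be the corresponding intertwining operator. The proof of the
next lemma adapts that of \cite[Theorem 1.1]{EP}, where $V$ is required to
be a direct summand of the tensor product.

\begin{lem}\label{lem:braid}
There is $t \in (W \bt W')_{[0]}$ such that $\CY_Z(t,z) \ne 0$.
\end{lem}

\begin{proof}
Suppose not. Take a vector of weight $0$ in $W' \bt W$ which $\ev$ maps to
$\1$. Let $T$ be the submodule generated by it and $c : T \to W' \bt W$ the
inclusion. Then $\pi = \ev \circ c$ is surjective. The vectors $t$ with
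$\CY_Z(t,z) = 0$ form a submodule. Therefore, our assumption implies that
\begin{equation}\label{eq:Z-zero}
Z \circ (c' \bt \id_W) = 0 \quad \text{for every morphism } c' : T \to W \bt
W'.
\end{equation}

For $M \in \CC$ and $f \in \End(W \bt M)$, set
\begin{equation*}
\tr f = (\ev \bt \id_M)(\id_{W'} \bt f)(c \bt \id_M) : T \bt M
\longrightarrow M.
\end{equation*}
For $g, g' \in \End M$ we have $\tr(\id_W \bt g) = g(\pi \bt \id_M)$ and
\begin{equation*}
\tr\big((\id_W \bt g)f(\id_W \bt g')\big) = g(\tr f)(\id_T \bt g').
\end{equation*}
Let $\sigma$ be the braiding. By its naturality and the hexagon axiom,
\begin{equation*}
(\ev \bt \id_W)(\id_{W'} \bt \sigma_{W,W}) = Z \circ (\sigma_{W,W'}^{-1} \bt
\id_W).
\end{equation*}
The same identity holds for the reverse braiding. Thus $\tr
\sigma_{W,W}^{\pm 1} = 0$ by \eqref{eq:Z-zero}.

Let $\sigma_i \in \End(W^{\bt n})$ be the braiding of the $i$th and the
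$(i+1)$st factors. Set $d_1 = \id$ and $d_j = \sigma_{j-1} \cdots
\sigma_2\sigma_1$ for $2 \le j \le n$. The braid relations give $\sigma_k
d_j = d_j \sigma_{k+1}$ for $k \le j-2$, so that
\begin{equation*}
d_j^{-1}d_i = (\sigma_i \cdots \sigma_2)\,\sigma_1^{-1}\,(\sigma_2^{-1}
\cdots \sigma_{j-1}^{-1}) \quad \text{for } i < j.
\end{equation*}
Hence $\tr(d_j^{-1}d_i) = 0$ whenever $i \ne j$.

Now, assume that $\sum_{i=1}^n d_i(\id_W \bt g_i) = 0$ with $g_i \in
\End(W^{\bt (n-1)})$. Multiply by $d_j^{-1}$ and apply $\tr$. We obtain
$g_j(\pi \bt \id) = 0$, and so $g_j = 0$, for $\pi \bt \id$ is surjective.
By induction, $\dim \End(W^{\bt n}) \ge n!$.

Let $a$ be the maximum of the lengths of $W \bt M$ for irreducible $M$. By
right exactness, $W^{\bt n}$ has length at most $a^n$. Thus $\dim
\End(W^{\bt n}) \le a^{2n}$, which is a contradiction for large $n$.
\end{proof}

\begin{prop}\label{prop:vacuum}
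$L(-1)M_{[0]} = 0$ for every $M \in \CC$.
\end{prop}

\begin{proof}
Suppose that $w \in M_{[0]}$ and $L(-1)w \ne 0$. Let $R$ be the submodule
generated by $L(-1)w$ and let $W$ be an irreducible quotient of $R$. The
image $y$ of $L(-1)w$ in $W$ is a nonzero vector of weight $1$. Note that
$L(0)$ is semisimple on $W$ and $W'$.

Let $u \in W' \subset R'$ be homogeneous, and extend it to a homogeneous
element $\tilde{u}$ of $M'$. Let $a_n$ be the sum of
$|\ell_{\tilde{u},w}(v)|^2$ over $v \in E \cap V_n$. Since $L(0)w = 0$,
\eqref{eq:bound} shows that $\sum_n a_n < \infty$. Differentiating
\eqref{eq:homogeneity}, we have $\ell_{u,y}(v) = (\wt u - n)
\ell_{\tilde{u},w}(v)$ for $v \in V_n$. The numbers $s^2(\wt u -
n)^2(1+s)^{-n}$ are bounded uniformly in $n \ge 0$ and $0 < s < 1$. Hence,
by dominated convergence,
\begin{equation}\label{eq:small-o}
\lim_{s \to 0} s^2\|\ell_{u,y}\|_s^2 = \lim_{s \to 0} \sum_n s^2(\wt u -
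n)^2(1+s)^{-n}a_n = 0.
\end{equation}

Let $x \in W$ and $x' \in W'$ be homogeneous. By \eqref{eq:homogeneity},
\eqref{eq:E} and the Cauchy--Schwarz inequality,
\begin{equation*}
|\la u, \CY_W(y,1+s)\CE_{W'}(x',1)x \ra| \le (1+s)^{\wt u - 1}
\|\ell_{u,y}\|_s\, \|\ell_{x,\Xi x'}\|_s.
\end{equation*}
The right hand side is $o(s^{-1-\wt x'})$ by \eqref{eq:bound} and
\eqref{eq:small-o}. Thus \eqref{eq:limit} gives $\la u, \CY_Z(t_0(y,x'),1)x
\ra = 0$. Since $u$ and $x$ are arbitrary,
\begin{equation}\label{eq:t0-zero}
\CY_Z(t_0(y,x'),z) = 0 \quad \text{for all } x' \in W'.
\end{equation}

Let $S$ be the span of the coefficients of $\CY_\bt(y,z)x'$, $x' \in W'$.
For $a \in V$ and large $N$, locality implies that $(z_1 -
z)^N Y(a,z_1)\CY_\bt(y,z)x'$ is zero modulo $S$. The exponents of $z$ in
$Y(a,z_1)\CY_\bt(y,z)x'$ are bounded below, so this series is itself zero
modulo $S$. That is, $S$ is a submodule of $W \bt W'$. The intertwining
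operator induced by $\CY_\bt$ with values in $(W \bt W')/S$ vanishes on $y$,
and hence on the irreducible module $W$. Therefore, $S = W \bt W'$. In
particular, the vectors $t_0(y,x')$ span $(W \bt W')_{[0]}$. Now
\eqref{eq:t0-zero} contradicts Lemma \ref{lem:braid}.
\end{proof}

\begin{thm}\label{thm:rational}
Let $V$ be a unitary $C_2$-cofinite vertex operator algebra.

$(1)$ $V$ is rational. In fact, every weak $V$-module is a direct sum of
irreducible ordinary modules.

$(2)$ Every irreducible module which is not isomorphic to $V$ has positive
lowest weight.
\end{thm}

\begin{proof}
The space $\Hom(V,M)$ is naturally isomorphic to the kernel of $L(-1)$ on
$M$ \cite[Section 4.7]{LL}, which is $M_{[0]}$ by Proposition
\ref{prop:vacuum}. Together with Proposition \ref{prop:weights}, this proves
(2). It also shows that $V$ is projective in $\CC$, for $M \mapsto M_{[0]}$
is exact.

We pass from projectivity to (1) as in \cite[Section 3]{DJX}. Consider a
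braided $\C$-linear abelian category with finite dimensional morphism spaces
whose unit has endomorphism algebra $\C$. By \cite[Theorem 1.1]{EP}, an
indecomposable object $W$ has left and right duals if the unit is a direct
summand of $M \bt W$ for some $M$ and $\dim \End(W^{\bt n}) < n!$ for some
$n$. Let $W \in \CC$ be irreducible. The first condition holds because $\ev$
splits, and the second was shown at the end of the proof of Lemma
\ref{lem:braid}. Thus $W$ has a dual $W^\ast$, and $M \mapsto M \bt W^\ast$
is exact. Then $\Hom(W,M) \cong \Hom(V, M \bt W^\ast)$ is exact in $M$.
Every irreducible object is therefore projective, and $\CC$ is semisimple.
By (i), every weak module is a sum of objects of $\CC$. Hence (1) holds.
\end{proof}

\begin{cor}\label{cor:join}
Let $V$ be any unitary vertex operator algebra.

$(1)$ Any family of $C_2$-cofinite unitary subalgebras of $V$ generates a
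rational and $C_2$-cofinite subalgebra. In particular, $V$ has a largest
rational and $C_2$-cofinite unitary subalgebra.

$(2)$ Any family of Virasoro vectors $e \in V_2$ of central charge less than
$1$ with $\theta e = e$ and $L(1)e = 0$ generates a rational and
$C_2$-cofinite subalgebra.
\end{cor}

\begin{proof}
For (1), apply Theorems \ref{thm:C2} and \ref{thm:rational} to the generated
subalgebra. Each $e$ in (2) generates a unitary subalgebra, which is a
simple Virasoro vertex operator algebra. It belongs to the discrete series
\cite{FQS}, and so it is $C_2$-cofinite \cite{DLM}. Thus (2) follows from
(1).
\end{proof}

Since $V^\natural$ is unitary \cite{DLin} and $V^\natural_1 = 0$, the
assertion (2) applies to every set of Ising vectors, that is, Virasoro
vectors of central charge $1/2$, in its positive definite real form.

\section{Principal subspaces and leading terms}\label{Sect:leading}
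Let $L$ be a positive definite even lattice with dual lattice $L^\ast$. We
construct $V_L$ from a bimultiplicative cocycle $\varepsilon$ with
$\varepsilon(\lambda,\lambda) = (-1)^{\la \lambda,\lambda \ra/2}$. It is
unitary, with $\theta e^\lambda = e^{-\lambda}$ and $\theta(\lambda(-1)\1) =
-\lambda(-1)\1$ for $\lambda \in L$ \cite{DLin}. If $A$ is a sublattice of
$L$ or a subspace of $\R \otimes L$, we write $\om_A$ for the conformal
vector of the Heisenberg subalgebra which it generates.

The space $V_{L^\ast} = \oplus_{\lambda \in L^\ast} M(1)e^\lambda$ is the
direct sum of all irreducible $V_L$-modules. Its module structure extends to
an intertwining operator $\CY$ of type $\binom{V_{L^\ast}}{V_{L^\ast}\
V_{L^\ast}}$ such that, for $F \in M(1)$, $\CY(e^\lambda,z)Fe^\mu$ is
\begin{equation}\label{eq:lattice-Y}
z^{\la \lambda,\mu \ra} \exp\Big( \sum_{n \ge 1} \frac{\lambda(-n)}{n}z^n
\Big) \exp\Big( -\sum_{n \ge 1} \frac{\lambda(n)}{n}z^{-n} \Big) F
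e^{\lambda+\mu}
\end{equation}
times a nonzero constant depending only on $\lambda$ and $\mu$
\cite[Chapter 12]{DL}.

Let $b = (b_i)_{i \in I}$ and $b' = (b'_i)_{i \in I}$ be dual bases of $\Q
\otimes L$, both contained in $L^\ast$. Set
\begin{equation*}
H_i(x) = \exp\Big( \sum_{n \ge 1} \frac{b_i(-n)}{n}x^n \Big) = \sum_{n \ge
0} H_{i,n}x^n.
\end{equation*}
Then $H_{i,0} = 1$, and $M(1)$ is a polynomial algebra in the $H_{i,n}$, $n
\ge 1$. Let $\deg_i F$ be the total degree of $F$ in $H_{i,1}, H_{i,2},
\ldots$. For $\lambda = \sum m_i b_i$ with $m \in \Z_{\ge 0}^I$, let
\begin{equation*}
\CP_\lambda = \{ Fe^\lambda \,|\, \deg_i F \le m_i \text{ for all } i\},
\end{equation*}
and let $\CP(b)$ be the sum of these spaces. Counting monomials, we have
\begin{equation}\label{eq:ch-P}
\ch \CP_\lambda = q^{\la \lambda,\lambda \ra/2}/(q)_m.
\end{equation}
The space $\CP(b)$ is a principal subspace in the sense of \cite{FS, MP}.
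The assertion (2) below is a form of the duality between principal subspaces
studied by Kawasetsu \cite{Kawasetsu}.

\begin{lem}\label{lem:principal}
$(1)$ The coefficients of $\CY(u,z)v$ with $u \in \CP_\lambda$ and $v \in
\CP_\mu$ span $\CP_{\lambda+\mu}$.

$(2)$ A vector $v \in V_{L^\ast}$ lies in $\CP(b)$ if and only if
$\CY(e^{b'_i},z)v \in V_{L^\ast}[[z]]$ for all $i$.
\end{lem}

\begin{proof}
Write $\lambda = \sum_s b_{i_s}$ and $\mu = \sum_t b_{j_t}$. Then
$\CP_\lambda$ and $\CP_\mu$ are spanned by the coefficients of $u(x) =
\prod_s H_{i_s}(x_s)e^\lambda$ and $v(y) = \prod_t H_{j_t}(y_t)e^\mu$,
respectively. The operator $\CY(u(x),z)$ is the normally ordered product of
the operators \eqref{eq:lattice-Y} for $b_{i_s}$ at $z + x_s$. Thus, up to a
nonzero constant, $\CY(u(x),z)v(y)$ equals
\begin{equation*}
\prod_{s,t}(z + x_s - y_t)^{\la b_{i_s},b_{j_t} \ra} \prod_s H_{i_s}(z+x_s)
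\prod_t H_{j_t}(y_t)\, e^{\lambda+\mu}.
\end{equation*}
The first product is a power of $z$ times a unit of $\C[z^{-1}][[x,y]]$, so
it does not affect the span of the coefficients. This proves (1).

For (2), we may assume that $v = Fe^\lambda$ with $F \ne 0$. Let $m_i = \la
\lambda, b'_i \ra$. In \eqref{eq:lattice-Y} for $e^{b'_i}$, the first
exponential is an invertible power series. The second one substitutes
$H_{i,n} - z^{-1}H_{i,n-1}$ for $H_{i,n}$, $n \ge 1$, and fixes the other
variables. The result is a polynomial in $z^{-1}$ with constant term $F$.
Its degree is exactly $d = \deg_i F$. Indeed, the coefficient of $z^{-d}$ is
obtained from the homogeneous part of $F$ of degree $d$ by the substitution
$H_{i,n} \mapsto -H_{i,n-1}$, which is injective on homogeneous polynomials
of degree $d$. Hence $\CY(e^{b'_i},z)v$ is a power series if and only if
$m_i$ is an integer and $m_i \ge \deg_i F$.
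\end{proof}

For a vector $\eta \in V_L$ of weight $2$, set
\begin{equation*}
N(\eta) = \{ v \in V_{L^\ast} \,|\, \eta_0 v = L(-1)v\}.
\end{equation*}
Thus $N(\om - \eta) = \ker \eta_0$. The space $N(\eta)$ contains $\1$, and
it is graded both by weight and by $L^\ast/L$. It is closed under the
coefficients of $\CY$, since $(\om - \eta)_0$ acts as a derivation.

\begin{lem}\label{lem:regular}
If $\eta_0 u = 0$ and $v \in N(\eta)$, then $\CY(u,z)v \in V_{L^\ast}[[z]]$.
In particular, if $u \in V_L$, then $u_n v = 0$ for $n \ge 0$.
\end{lem}

\begin{proof}
Let $D = (\om - \eta)_0$. Then $Du = L(-1)u$ and $Dv = 0$, so that
$\frac{d}{dz}\CY(u,z)v = D\CY(u,z)v$. Hence the lowest exponent of $z$
occurring in any congruence class modulo $\Z$ must be $0$.
\end{proof}

Fix an injective $\Q$-linear map $f : \Q \otimes L \to \R$. For $0 \ne v \in
V_{L^\ast}$, let $\lt v$ be the nonzero component of $v$ in $M(1)e^\lambda$
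with $f(\lambda)$ largest. For a graded subspace $N$, let $\lt N$ be the
span of the leading terms of its elements. Then $\ch \lt N = \ch N$. Each
coefficient of $\CY(\lt u,z)\lt v$ is either zero or the leading term of the
corresponding coefficient of $\CY(u,z)v$.

\begin{prop}\label{prop:sandwich}
Suppose that $e^{b'_i} \in \lt N(\om - \eta)$ for all $i$.

$(1)$ $\lt N(\eta) \subset \CP(b)$.

$(2)$ If also $e^{b_i} \in \lt N(\eta)$ for all $i$, then $\lt N(\eta) =
\CP(b)$ and $\lt N(\om - \eta) = \CP(b')$.
\end{prop}

\begin{proof}
Take $\chi_i \in N(\om - \eta)$ with $\lt \chi_i = e^{b'_i}$ and let $v \in
N(\eta)$. By Lemma \ref{lem:regular}, $\CY(\chi_i,z)v$ is a power series,
and hence so is $\CY(e^{b'_i},z)\lt v$. Thus (1) follows from Lemma
\ref{lem:principal} (2).

The space $\lt N(\eta)$ is closed under the coefficients of $\CY$. In the
case (2), it contains $\CP_{b_i}$, which is spanned by the coefficients of
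$\CY(e^{b_i},z)\1$. Then it contains $\CP(b)$ by Lemma \ref{lem:principal}
(1). The last equality follows by symmetry.
\end{proof}

\section{$W_Y$ and its leading terms}\label{Sect:WY}
Let $Y$ be a connected Dynkin diagram of type $ADE$ with rank $r$, Coxeter
number $h$, root system $\Delta$, root lattice $Q$, simple roots $\be_i$,
fundamental weights $\varpi_i$ and Lie algebra $\g$. Let $A = \sqrt{2}Q$,
with the trivial cocycle. Following \cite{DLMN}, we consider the vectors
\begin{equation}\label{eq:omega-Y}
\om_Y = \frac{1}{h+2}\Big( 2\om_A + \sum_{\be \in \Delta} e^{\sqrt{2}\be}
\Big), \qquad \om^{\pm}(\gm) = \frac{1}{16}\gm(-1)^2\1 \pm \frac{1}{4}(e^\gm
+ e^{-\gm})
\end{equation}
of $V_A$, where $\gm \in \sqrt{2}\Delta$. Set
\begin{equation*}
W_Y = N(\om_Y) \cap V_A, \qquad \Omega_Y = N(\om_Y) \cap V_{\sqrt{2}Q^\ast}.
\end{equation*}
If $Y = A_{k-1}$, then $W_Y$ is the parafermion algebra $K_0$ \cite{LY,
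DLY}.

We recall how $W_Y$ arises as a commutant. Identify $A$ with $\{(x,-x) \,|\,
x \in Q\}$. Then $V_A$ is the commutant of the diagonal Heisenberg algebra
in $V_Q \otimes V_Q = L_\g(1,0)^{\otimes 2}$. Let $J^a$ and $J_a$ be dual
bases of $\g$. The Sugawara vector of the diagonal subalgebra $L_\g(2,0)$ is
\begin{equation*}
\om_{Q \oplus Q} - \frac{1}{h+2}\Big( \om_{Q \oplus Q} - \sum_a J^a \otimes
J_a \Big) = \om_{Q \oplus Q} - \om_Y,
\end{equation*}
since the vector dual to $e^\be$ is $-e^{-\be}$. Hence $W_Y$ is the
commutant of $L_\g(2,0)$, with conformal vector $\om_Y$. Likewise,
$\Omega_Y$ is identified with the space of $\g[t]$-invariants in $V_{Q^\ast}
\otimes V_{Q^\ast}$. The same calculation for the subalgebra $sl_2$ attached
to a root $\be$ shows that $\om^-(\sqrt{2}\be) \in L_\g(2,0)$. Therefore,
\begin{equation}\label{eq:minus-kills}
\om^-(\gm)_0\, \Omega_Y = 0 \quad \text{for } \gm \in \sqrt{2}\Delta.
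\end{equation}

By \cite{ACL}, the commutant $W_Y$ is the simple principal $W$-algebra of
$\g$ with the nondegenerate admissible level $-h + (h+1)/(h+2)$. Thus $W_Y$
is $C_2$-cofinite \cite{Arakawa}.

\begin{prop}\label{prop:WY}
Let $\gm_i = \sqrt{2}\be_i$ and $b_i = \sqrt{2}\varpi_i$, and assume that
$f(\gm_i) > 0$ for all $i$. Then $\lt \Omega_Y = \CP(b)$ and $\lt W_Y =
\CP(b) \cap V_A$.
\end{prop}

\begin{proof}
The basis dual to $b$ is $b'_i = \gm_i/2 \in A^\ast$. Let $\gm = \gm_i$, and
identify the $V_{\Z\gm}$-submodule of $V_{A^\ast}$ generated by $e^{\gm/2}$
with $V_{\Z\gm + \gm/2}$, with the trivial cocycle. On this submodule $L(-1)
= \om^+(\gm)_0 + \om^-(\gm)_0$. We have
\begin{equation*}
L(-1)e^{\pm\gm/2} = \pm\tfrac{1}{2}\gm(-1)e^{\pm\gm/2}, \qquad (e^{\pm\gm})_0
e^{\mp\gm/2} = \pm\gm(-1)e^{\pm\gm/2}.
\end{equation*}
Hence $\om^+(\gm)_0$ annihilates $\chi = e^{\gm/2} - e^{-\gm/2}$, that is,
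$\chi \in N(\om^-(\gm))$. Since $\om_Y \in \Omega_Y$,
\eqref{eq:minus-kills} and Lemma \ref{lem:regular} give $(\om_Y)_0\chi = 0$.
Now $\lt \chi = e^{b'_i}$, and so $\lt \Omega_Y \subset \CP(b)$ by
Proposition \ref{prop:sandwich} (1).

It remains to compare the characters. The following calculation is that of
Cherednik and Feigin \cite{CF}. Let
\begin{equation*}
\delta = \prod_{\be > 0}(1 - x^{-\be}) \prod_{n \ge 1}\Big( (1-q^n)^r
\prod_{\be \in \Delta}(1 - q^n x^\be) \Big),
\end{equation*}
and let $\CT$ denote the coefficient of $x^0$. Consider an irreducible
integrable highest weight module of level $2$ whose top level has highest
weight $\Lambda$ and is placed in degree $0$. By the Weyl--Kac formula, the
constant term of $\delta$ times its character is $1$ if $\Lambda = 0$ and
$0$ otherwise. This is because $\Lambda + \rho$ and the Weyl vector $\rho$
both lie in the open fundamental alcove of level $h+2$. By complete
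reducibility, $\ch \Omega_Y = \CT(\delta\Theta^2)$, where
\begin{equation*}
\Theta(x) = \Theta(x^{-1}) = \prod_{n \ge 1}(1-q^n)^{-r} \sum_{\mu \in
Q^\ast} q^{\la \mu,\mu \ra/2}x^\mu
\end{equation*}
is the character of $V_{Q^\ast}$.

For a dominant weight $\lambda = \sum m_i\varpi_i$, let $P_\lambda(x)$ be
the Macdonald polynomial at $t = 0$. The orthogonality relation and the
expansion of the theta function read
\begin{equation*}
\CT\big(\delta P_\lambda(x)P_\mu(x^{-1})\big) = \delta_{\lambda,\mu}(q)_m,
\qquad \Theta(x) = \sum_\lambda \frac{q^{\la \lambda,\lambda \ra/2}}{(q)_m}
P_\lambda(x)
\end{equation*}
\cite{CF} (see \cite{KL} also). Thus $\ch \Omega_Y = \sum_\lambda q^{\la
\lambda,\lambda \ra}/(q)_m$, which is $\ch \CP(b)$ by \eqref{eq:ch-P}. This
proves the first equality. The second one follows, since $\Omega_Y$ is
graded by the cosets of $A$.
\end{proof}

\section{$K$ and its commutant}\label{Sect:K}

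\subsection{Commuting Cartan matrices}
Let $\Gamma$ and $\Gamma'$ be two graphs on the same finite vertex set $I$,
each of which is a disjoint union of Dynkin diagrams of type $ADE$. Let $C$
and $C'$ be their Cartan matrices. We assume that $CC' = C'C$, and that two
vertices in the same connected component of one graph are never adjacent in
the other. The main example is the product of two Dynkin diagrams, treated
in Section \ref{subsec:XY}. Further examples are found among the admissible
bigraphs classified by Stembridge \cite{Stembridge}, which describe the
Zamolodchikov periodic quivers \cite{GP}.

Let $L = \oplus_{i \in I}\Z\gm_i$ be the lattice with the positive definite
Gram matrix $CC'$. For $J \subset I$, set $L_J = \oplus_{i \in J}\Z\gm_i$.
By our assumption, $\la \gm_i,\gm_j \ra = 2C'_{ij}$ if $i$ and $j$ lie in a
component $Y$ of $\Gamma'$, and $\la \gm_i,\gm_j \ra = 2C_{ij}$ if they lie
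in a component $X$ of $\Gamma$. Thus $L$ is even, and $L_Y$ and $L_X$ are
$\sqrt{2}$ times the root lattices of type $Y$ and $X$. Set
\begin{equation*}
b_i = \sum_j (C'^{-1})_{ij}\gm_j, \qquad b'_i = \sum_j (C^{-1})_{ij}\gm_j.
\end{equation*}
These are dual bases contained in $L^\ast$. Their Gram matrices are
$CC'^{-1}$ and $C'C^{-1}$, respectively.

For a component $Y$ of $\Gamma'$, the elements $e^{\gm_i}$, $i \in Y$,
commute in the twisted group algebra of $L$. Hence the algebra $V_A$ of
Section \ref{Sect:WY} is identified with $V_{L_Y} \subset V_L$ by
$e^{\sqrt{2}\be_i} \mapsto e^{\gm_i}$. The module $V_{\sqrt{2}Q^\ast}$ is
then identified with the $V_{L_Y}$-submodule of $V_{L^\ast}$ generated by
the $e^\lambda$, $\lambda \in \sum_{i \in Y}\Z b_i$, on which $L(-1) =
(\om_{L_Y})_0$. We keep the symbols $\om_Y$, $W_Y$ and $\Omega_Y$ for the
images.

For a component $X$ of $\Gamma$ we do the same with the opposite sign,
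$e^{\sqrt{2}\be_i} \mapsto -e^{\gm_i}$, and denote the images by $\om'_X$,
$W'_X$ and $\Omega'_X$. Let $\om_i^\pm = \om^\pm(\gm_i) \in V_L$. Then
\eqref{eq:minus-kills} becomes
\begin{equation}\label{eq:signs}
(\om_i^-)_0\,\Omega_Y = 0 \quad \text{for } i \in Y, \qquad
(\om_i^+)_0\,\Omega'_X = 0 \quad \text{for } i \in X.
\end{equation}

Since $\theta$ fixes $\om_Y$ and $L(1)$ acts on $W_Y$ as $(\om_Y)_2$, $W_Y$
is a unitary subalgebra of $V_L$. The same is true of $W'_X$. Let $K$ be the
subalgebra generated by all $W_Y$, and $K'$ the subalgebra generated by all
$W'_X$.

\begin{lem}\label{lem:commute}
For $n \ge 0$, we have $a_n\Omega_Y = 0$ if $a \in K'$, and $a_n\Omega'_X =
0$ if $a \in K$.
\end{lem}

\begin{proof}
Fix $X$ and $Y$, and let $S = X \cap Y$. The vectors $\gm_i$, $i \in S$, are
mutually orthogonal and of norm $4$. For $j \in Y$ and $k \in X$,
\begin{equation*}
\la \gm_j,\gm_k \ra = \sum_{i \in S} C'_{ji}C_{ik} = \frac{1}{4}\sum_{i \in
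S} \la \gm_j,\gm_i \ra \la \gm_i,\gm_k \ra.
\end{equation*}
Hence the orthogonal complement $B$ of $L_S$ in $\R \otimes L_Y$ is
orthogonal to $L_X$. Set $\eta = \om_B + \sum_{i \in S}\om_i^+$. Then
$\om_{L_Y} = \eta + \sum_{i \in S}\om_i^-$, so that $\Omega_Y \subset
N(\eta)$ by \eqref{eq:signs}. Moreover, $\eta_0 W'_X = 0$ by
\eqref{eq:signs} and the orthogonality of $B$ and $L_X$. Lemma
\ref{lem:regular} gives $a_n\Omega_Y = 0$ for $a \in W'_X$ and $n \ge 0$. By
the iterate formula, the vectors $a$ with this property form a subalgebra.
This proves the first assertion. The second one is obtained by exchanging
the two graphs and the two signs.
\end{proof}

\begin{thm}\label{thm:K}
$(1)$ $K$ and $K'$ are unitary, rational and $C_2$-cofinite.

$(2)$ $K$ and $K'$ are commutants of each other in $V_L$.

$(3)$ $\widetilde{K} = N(\om_K)$ is an ordinary $K$-module with
$\widetilde{K} \cap V_L = K$, and
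\begin{equation}\label{eq:Nahm}
\ch \widetilde{K} = \sum_{m \in \Z_{\ge 0}^I}
\frac{q^{\frac{1}{2}m^{T}CC'^{-1}m}}{(q)_m}.
\end{equation}
The character of $K$ is the part of this sum with $m \in C'\Z^I$. The same
holds for $K'$ with $C$ and $C'$ interchanged.
\end{thm}

\begin{proof}
The assertion (1) is a case of Corollary \ref{cor:join}, since $W_Y$ and
$W'_X$ are $C_2$-cofinite.

Choose $f$ with $f(\gm_i) > 0$ for all $i \in I$. Since $\om - \om_K \in
K^c$, we have $(\om_Y)_0(\om - \om_K) = 0$. Then $(\om - \om_K)_0$
annihilates $\Omega_Y \subset N(\om_Y)$ by Lemma \ref{lem:regular}. That is,
$\Omega_Y \subset N(\om_K)$. We also have $\Omega'_X \subset N(\om - \om_K)$
by Lemma \ref{lem:commute}. Proposition \ref{prop:WY} shows that $e^{b_i}
\in \lt \Omega_Y$ for $i \in Y$ and $e^{b'_i} \in \lt \Omega'_X$ for $i \in
X$. Therefore, Proposition \ref{prop:sandwich} gives
\begin{equation}\label{eq:lt-K}
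\lt N(\om_K) = \CP(b), \qquad \lt N(\om - \om_K) = \CP(b').
\end{equation}

Let $\lambda = \sum m_i b_i \in L$ with $m \in \Z_{\ge 0}^I$. Since $L$ is
the direct sum of the subgroups $L_Y$, each $\lambda_Y = \sum_{i \in Y}m_i
b_i$ lies in $L_Y$. Thus $\CP_{\lambda_Y} \subset \lt W_Y$ by Proposition
\ref{prop:WY}, and so $\CP_\lambda \subset \lt K$ by Lemma
\ref{lem:principal} (1). Now $K \subset N(\om_K) \cap V_L$, and by
\eqref{eq:lt-K} the space of leading terms of the latter is $\CP(b) \cap
V_L$. Comparing the characters, we obtain $K = N(\om_K) \cap V_L$.

By Lemma \ref{lem:commute}, $K' \subset K^c = N(\om - \om_K) \cap V_L$. The
same argument shows that $K' = K^c$. In particular, $\om_{K'} = \om -
\om_K$, and the commutant of $K'$ is $N(\om_K) \cap V_L = K$. Hence (2)
holds.

Finally, $\widetilde{K}$ is invariant under $K$, and $(\om_{K'})_1$
annihilates it by Lemma \ref{lem:regular}. Thus $(\om_K)_1 = L(0)$ on
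$\widetilde{K}$. The formulas in (3) follow from \eqref{eq:lt-K} and
\eqref{eq:ch-P}.
\end{proof}

\subsection{Case $I = X \times Y$}\label{subsec:XY}
Let $X$ and $Y$ be connected Dynkin diagrams of type $ADE$, with root
systems $\Delta_X$, $\Delta_Y$ and root lattices $Q_X$, $Q_Y$. Take $I = X
\times Y$, $C = C_X \otimes 1$ and $C' = 1 \otimes C_Y$. Then $L = Q_X
\otimes Q_Y$, and we write $K = K(X,Y)$. Any two choices of the cocycle are
related by an isomorphism fixing all $e^{\gm_i}$, so $K(X,Y)$ does not
depend on this choice. The automorphism $e^{\gm_i} \mapsto -e^{\gm_i}$ of
$V_L$ shows that $K' \cong K(Y,X)$.

\begin{thm}\label{thm:XY}
The unitary, rational and $C_2$-cofinite vertex operator algebra $K(X,Y)$
has central charge
\begin{equation*}
c(X,Y) = \frac{r_X r_Y h_X}{h_X + h_Y}.
\end{equation*}
Its commutant in $V_{Q_X \otimes Q_Y}$ is isomorphic to $K(Y,X)$. The Nahm
sum \eqref{eq:Nahm} with matrix $C_X \otimes C_Y^{-1}$ is the character of a
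$K(X,Y)$-module.
\end{thm}

\begin{proof}
Only the central charge remains to be calculated. Let $\phi$ be an integral
bilinear form on $Q_Y$ with $\phi(y,y) = \la y,y \ra/2$. We use the cocycle
\begin{equation*}
\varepsilon(x \otimes y, x' \otimes y') = (-1)^{\la x,x' \ra \phi(y,y')}.
\end{equation*}
For any roots $\al \in \Delta_X$ and $\be \in \Delta_Y$, the maps $y \mapsto
e^{\al \otimes y}$ and $x \mapsto (-1)^{\la x,x \ra/2}e^{x \otimes \be}$ are
multiplicative. They give copies of $W_Y$ and $W_X$ in $V_L$, whose
conformal vectors $\om_\al$ and $\om'_\be$ satisfy
\begin{align*}
(h_Y+2)\om_\al &= 2\om_{\al \otimes Q_Y} + \sum_{\be \in \Delta_Y} e^{\al
\otimes \be},\\
(h_X+2)\om'_\be &= 2\om_{Q_X \otimes \be} - \sum_{\al \in \Delta_X} e^{\al
\otimes \be}.
\end{align*}
For simple roots these copies are the generators of $K$ and $K'$. The proof
of Lemma \ref{lem:commute} applies to arbitrary $\al$ and $\be$, with $\eta
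= \om_B + \om^+(\al \otimes \be)$ and $B = \al \otimes \be^\perp$. Hence
$\om_\al \in (K')^c = K$ and $\om'_\be \in K^c = K'$.

Let $G$ be the sum of $e^{\al \otimes \be}$ over $\al > 0$ and $\be \in
\Delta_Y$. The orthogonal projections onto the positive roots of $X$ add up
to $h_X/2$ times the identity, and similarly for $Y$. Summing the above
equations over the positive roots, we obtain $h_X\om + G \in K$ and $h_Y\om
- G \in K'$. Since $\om = \om_K + \om_{K'}$ and $K \cap K' = \C\1$, it
follows that
\begin{equation*}
\om_K = \frac{1}{h_X + h_Y}(h_X\om + G).
\end{equation*}
Now, $(\om|G) = 0$ and $2(\om|\om) = r_Xr_Y$. Thus the central charge
$2(\om_K|\om_K) = 2(\om|\om_K)$ is as stated.
\end{proof}

For $(X,Y) = (A_1,A_{k-1})$ we recover $K_0$ and its central charge
$2(k-1)/(k+2)$. For $Y = E_8$, the algebra $W_Y$ is generated by an Ising
vector. The algebras $K(D_4,E_8)$, $K(E_6,E_8)$, $K(E_7,E_8)$ and
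$K(E_8,E_8)$ are thus generated by $4$, $6$, $7$ and $8$ Ising vectors, and
their central charges are $16/3$, $96/7$, $21$ and $32$, respectively.

\begin{rmk}
We have not classified the irreducible $K(X,Y)$-modules. When neither
diagram is of type $A$, we do not know whether $K(X,Y)$ can always be
obtained from affine and lattice vertex operator algebras by taking
commutants, orbifolds and extensions.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Abe}
T. Abe, A $\Z_2$-orbifold model of the symplectic fermionic vertex operator
superalgebra, \emph{Math. Z.} \textbf{255} (2007), 755--792.

\bibitem{ABD}
T. Abe, G. Buhl and C. Dong, Rationality, regularity, and
$C_2$-cofiniteness, \emph{Trans. Amer. Math. Soc.} \textbf{356} (2004),
3391--3402.

\bibitem{AM}
D. Adamovi\'c and A. Milas, On the triplet vertex algebra $W(p)$, \emph{Adv.
Math.} \textbf{217} (2008), 2664--2699.

\bibitem{Arakawa}
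T. Arakawa, Associated varieties of modules over Kac--Moody algebras and
$C_2$-cofiniteness of $W$-algebras, \emph{Int. Math. Res. Not.} (2015),
11605--11666.

\bibitem{ACL}
T. Arakawa, T. Creutzig and A. R. Linshaw, $W$-algebras as coset vertex
algebras, \emph{Invent. Math.} \textbf{218} (2019), 145--195.

\bibitem{ALY}
T. Arakawa, C. H. Lam and H. Yamada, Zhu's algebra, $C_2$-algebra and
$C_2$-cofiniteness of parafermion vertex operator algebras, \emph{Adv.
Math.} \textbf{264} (2014), 261--295.

\bibitem{Buhl}
G. Buhl, A spanning set for VOA modules, \emph{J. Algebra} \textbf{254}
(2002), 125--151.

\bibitem{CKLW}
S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator
algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.}
\textbf{254} (2018), no. 1213.

\bibitem{CL}
H.-Y. Chen and C. H. Lam, Weyl groups and vertex operator algebras generated
by Ising vectors satisfying $(2B,3C)$ condition, arXiv:1305.7307.

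\bibitem{CF}
I. Cherednik and B. Feigin, Rogers--Ramanujan type identities and Nil-DAHA,
\emph{Adv. Math.} \textbf{248} (2013), 1050--1088.

\bibitem{DJX}
C. Dong, X. Jiao and F. Xu, On the Haagerup vertex operator algebras,
arXiv:2611.04778.

\bibitem{DLY}
C. Dong, C. H. Lam and H. Yamada, $W$-algebras related to parafermion
algebras, \emph{J. Algebra} \textbf{322} (2009), 2366--2403.

\bibitem{DL}
C. Dong and J. Lepowsky, \emph{Generalized Vertex Algebras and Relative
Vertex Operators}, Progress in Math. 112, Birkh\"auser, 1993.

\bibitem{DLM}
C. Dong, H. Li and G. Mason, Modular-invariance of trace functions in
orbifold theory and generalized moonshine, \emph{Comm. Math. Phys.}
\textbf{214} (2000), 1--56.

\bibitem{DLMN}
C. Dong, H. Li, G. Mason and S. P. Norton, Associative subalgebras of the
Griess algebra and related topics, in \emph{The Monster and Lie Algebras},
de Gruyter, 1998, 27--42.

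\bibitem{DLin}
C. Dong and X. Lin, Unitary vertex operator algebras, \emph{J. Algebra}
\textbf{397} (2014), 252--277.

\bibitem{DR}
C. Dong and L. Ren, Representations of the parafermion vertex operator
algebras, \emph{Adv. Math.} \textbf{315} (2017), 88--101.

\bibitem{EP}
P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate
growth in braided categories, arXiv:2412.17681.

\bibitem{FS}
B. Feigin and A. Stoyanovsky, Quasi-particles models for the representations
of Lie algebras and geometry of flag manifold, arXiv:hep-th/9308079.

\bibitem{FLM}
I. Frenkel, J. Lepowsky and A. Meurman, \emph{Vertex Operator Algebras and
the Monster}, Pure and Applied Math. 134, Academic Press, 1988.

\bibitem{FQS}
D. Friedan, Z. Qiu and S. Shenker, Details of the non-unitarity proof for
highest weight representations of the Virasoro algebra, \emph{Comm. Math.
Phys.} \textbf{107} (1986), 535--542.

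\bibitem{GP}
P. Galashin and P. Pylyavskyy, The classification of Zamolodchikov periodic
quivers, \emph{Amer. J. Math.} \textbf{141} (2019), 447--484.

\bibitem{Huang}
Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic
tensor product theory, \emph{J. Pure Appl. Algebra} \textbf{213} (2009),
458--475.

\bibitem{HLZ}
Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory
for generalized modules for a conformal vertex algebra, I--VIII,
arXiv:1012.4193 and its sequels.

\bibitem{JL}
C. Jiang and Z. Lin, Tensor decomposition, parafermions, level-rank duality,
and reciprocity law for vertex operator algebras, arXiv:1406.4191.

\bibitem{KL}
S. Kato and S. Loktev, A Weyl module stratification of integrable
representations, \emph{Comm. Math. Phys.} \textbf{368} (2019), 113--141.

\bibitem{Kawasetsu}
K. Kawasetsu, On the commutant of the principal subalgebra in the $A_1$
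lattice vertex algebra, \emph{Lett. Math. Phys.} \textbf{113} (2023).

\bibitem{KKMM}
R. Kedem, T. R. Klassen, B. M. McCoy and E. Melzer, Fermionic quasi-particle
representations for characters of $(G^{(1)})_1 \times
(G^{(1)})_1/(G^{(1)})_2$, \emph{Phys. Lett. B} \textbf{304} (1993),
263--270.

\bibitem{LY}
C. H. Lam and H. Yamada, Decomposition of the lattice vertex operator
algebra $V_{\sqrt{2}A_l}$, \emph{J. Algebra} \textbf{272} (2004), 614--624.

\bibitem{LL}
J. Lepowsky and H. Li, \emph{Introduction to Vertex Operator Algebras and
Their Representations}, Progress in Math. 227, Birkh\"auser, 2004.

\bibitem{McRae}
R. McRae, On rationality for $C_2$-cofinite vertex operator algebras,
arXiv:2108.01898.

\bibitem{MP}
A. Milas and M. Penn, Lattice vertex algebras and combinatorial bases:
general case and $W$-algebras, \emph{New York J. Math.} \textbf{18} (2012),
621--650.

\bibitem{Miyamoto}
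M. Miyamoto, Modular invariance of vertex operator algebras satisfying
$C_2$-cofiniteness, \emph{Duke Math. J.} \textbf{122} (2004), 51--91.

\bibitem{Nahm}
W. Nahm, Conformal field theory and torsion elements of the Bloch group, in
\emph{Frontiers in Number Theory, Physics, and Geometry II}, Springer, 2007,
67--132.

\bibitem{Stembridge}
J. R. Stembridge, Admissible $W$-graphs and commuting Cartan matrices,
\emph{Adv. in Appl. Math.} \textbf{44} (2010), 203--224.

\bibitem{SW}
K. Sun and H. Wang, Dynkin diagrams, generalized Nahm sums and 2d CFTs,
arXiv:2604.00847.

\end{thebibliography}

\end{document}
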